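\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\title[Finiteness without an upper curvature bound]{Diffeomorphism Finiteness in Low Dimensions and Homotopy Group Finiteness without an Upper Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in each dimension $m<7$ there are only finitely many diffeomorphism types of simply connected closed manifolds with sectional curvature $K\ge -C$ and diameter $\le D$ whose balls of a fixed radius have non-collapsed universal covers. The last condition holds if the curvature is bounded above, and also if the volume is bounded below. For $m\ne4$ a lower Ricci bound suffices, provided the local covers have a common contractibility function.

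Under the same hypotheses, and in every dimension, all these manifolds are quotients of finitely many closed manifolds by free torus actions. Homotopy group finiteness and the $\pi_2$-Finiteness Theorem therefore extend to this setting as well.
\end{abstract}

\maketitle

\section*{Introduction}

Tuschmann [T] proved that for $m<7$ the bounds $|K|\le C$ and $\diam\le D$ leave only finitely many diffeomorphism types of simply connected closed $m$-manifolds. We show that only one weak consequence of the upper curvature bound is needed for this: small balls do not collapse once they are unwrapped.

Fix $\rho>0$. For $x\in M$ let $\tilde B_x$ be the Riemannian universal cover of the ball $B(x,\rho)$, and let $\tilde x$ be a lift of $x$. A \emph{contractibility function} is a non-decreasing function $\varphi$ on an interval $(0,R]$ with $\varphi(t)\ge t$ and $\lim_{t\to0}\varphi(t)=0$. Let $\M=\M(m,C,D,\rho,\varphi)$ be the class of simply connected closed Riemannian $m$-manifolds with $\Ric\ge -C$ and $\diam\le D$ such that
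\[
B(\tilde x,t)\ \text{ is contractible in }\ B(\tilde x,\varphi(t))\subset\tilde B_x
\qquad\text{for all }x\in M,\ t\le R .
\]

\begin{theorem}
Let $m<7$.

\emph{(a)} For given $C,D,\rho,v>0$, only finitely many diffeomorphism types of simply connected closed $m$-manifolds carry a metric with
\[
K\ge -C,\qquad \diam\le D,\qquad \vol B(\tilde x,\rho/4)\ge v\quad\text{for all }x .
\]

\emph{(b)} The class $\M(m,C,D,\rho,\varphi)$ contains finitely many diffeomorphism types if $m\neq4$, and finitely many homeomorphism types if $m=4$.
\end{theorem}

Neither part bounds the curvature from above or the volume of $M$ from below.

The manifolds in (a) lie in a class $\M$, in any dimension. This is the contractibility estimate of Grove and Petersen [GP], whose proof needs triangle and volume comparison only in a ball of fixed radius and so applies to $\tilde B_x$. By [CFG] (see also [R], [W]), every closed manifold with $|K|\le C$ satisfies the volume condition in (a), with $\rho$ and $v$ depending only on $m$ and $C$. Thus Theorem 1 contains the main theorem of [T].

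The closest earlier results are the following.

\begin{itemize}
\item The bounds $K\ge-C$, $\diam\le D$, $\vol\ge v$ give diffeomorphism finiteness. For $m\ge5$ this is due to Grove, Petersen and Wu [GPW]. For $m=4$ it was stated by Pro and Wilhelm [PrW], and it follows from the recent stability theorem of Ge, Qian and Tuschmann [GQT].

\item A Gromov--Hausdorff precompact class of closed Riemannian $n$-manifolds, $n\ge5$, whose own balls have a common contractibility function contains finitely many diffeomorphism types ([GPW] and Ferry [Fe], with the smoothing theory of [KS]). We refer to this as \emph{Ferry's theorem}.

\item For simply connected manifolds, $|K|\le C$ and $\diam\le D$ give diffeomorphism finiteness if $m<7$ ([T], and independently Fang and Rong [FR]), or if $\pi_2$ is finite (Petrunin and Tuschmann [PT], and [FR]; see [RY] for universal covers). They also leave finitely many possibilities for each homotopy group [T].

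\item Collapse with non-collapsed local covers is the subject of a program of Rong [R]. If $\Ric\ge -C$ and the local covers are almost Euclidean at all small scales, Ricci flow produces a metric of bounded curvature [HKRX], and the preceding item applies. See also Wang [W] for this case.
\end{itemize}

Theorem 1 allows collapse and, at the same time, local covers with singular limits. None of the results above covers this situation.

The hypotheses cannot simply be omitted. The Aloff--Wallach spaces show that the theorem fails for $m=7$, as explained in [T]. The nonnegatively curved $S^2$-bundles over $S^4$ of Grove and Ziller [GZ] show that for $m=6$ some condition on the local covers is necessary. In (b), contractibility cannot be replaced by a volume bound. This is shown by Perelman's four-manifolds [Pe] with positive Ricci curvature, bounded diameter, volume bounded below and unbounded $b_2$, and by their products with $S^2$.

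\head{Question.} Can the condition on the local covers be dropped from (a) when $m=4$ or $m=5$?

\medskip
This is what remains of the question raised in [T], and we do not settle it. Theorem 1 shows that in a sequence of counterexamples the local covers would have to collapse at every fixed radius.

Our other two results hold in all dimensions. They extend the homotopy group theorem of [T], the $\pi_2$-Finiteness Theorem, and the description by torus quotients in [PT].

\begin{theorem}
For each $j\ge2$ the groups $\pi_j(M)$, $M\in\M$, fall into finitely many isomorphism classes. If $m\ge5$, the members of $\M$ with finite $\pi_2$ fall into finitely many diffeomorphism types.
\end{theorem}

\begin{theorem}
There are finitely many closed smooth manifolds such that every $M\in\M$ is diffeomorphic to the quotient of one of them by a free smooth torus action.
\end{theorem}

The idea of passing to a torus bundle over $M$ comes from [PT], and the use of the classifications of Barden and Zhubr follows [T]. Those papers rely on the torus actions of Cheeger--Fukaya--Gromov theory, which are not available here. We show instead that the short loops of $M$ generate a single abelian lattice. From the way this lattice multiplies with short paths we build a torus bundle over $M$ whose total space does not collapse, and we apply Ferry's theorem to it. Groups presented by short loops go back to Gromov [G] and Fukaya and Yamaguchi [FY], and Lemma 2 below is related to the structure theory of [BGT]. The input from Ricci limit spaces is a result of Pan and Wang [PW].

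\section*{Proofs}

We work with sequences $M_i\in\M$, pass to subsequences freely, and usually omit the index $i$. ``Bounded'' means bounded independently of $i$. Assertions are made for large $i$, and the symbols $\to$ and $o(1)$ refer to $i\to\infty$. All three theorems rest on the following statement, which is proved last.

\begin{proposition}
Every sequence $(M,g)$ in $\M$ has a subsequence with the following property. There are Euclidean vector spaces $V$ of a fixed dimension $l$, lattices $Z\subset V$, and principal $V/Z$-bundles $q\colon E\to M$ with connection forms $\theta$ such that:
\begin{enumerate}
\item The manifolds $(E,q^*g+|\theta|^2)$ have bounded diameter, a common doubling constant and a common contractibility function.
\item The curvature forms $\Omega$ are bounded, and $V^*$ is spanned by boundedly many linear forms of bounded norm which are integral on $Z$.
\item Either $l=0$ and all projections $B(\tilde x,\delta)\to M$ are injective for some fixed $\delta>0$, or $\vol M\to0$ and $\chi(M)=0$.
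\end{enumerate}
\end{proposition}

By (1) the manifolds $E$ form a precompact class, so Ferry's theorem applies to them when $\dim E\ge5$.

\head{Proof of Theorem 1.}
For $m\le3$ only spheres occur. By Theorem 2 there are finitely many possibilities for $H_2(M;\Z)\cong\pi_2(M)$. This group determines $M$ up to finitely many homeomorphism types if $m=4$ [Fr], and up to finitely many diffeomorphism types if $m=5$ [B].

In the remaining cases, suppose that there is a sequence of pairwise non-diffeomorphic examples and apply the Proposition.

In (a) with $m=4$ we have $\chi(M)\ge2$, so the first alternative of (3) holds. Volume comparison in $\tilde B_x$ then bounds $\vol M$ from below. By [GQT, Theorem 1.1], the terms of a convergent sequence of closed four-manifolds with $K\ge-C$, bounded diameter and volume bounded below are eventually diffeomorphic. This is a contradiction. The preprint [GQT] is used nowhere else.

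Let $m=6$. By Ferry's theorem we may assume that all the $E$ are diffeomorphic. Then $l>0$, so $\vol M\to0$ and $\chi(M)=0$. We claim:
\begin{equation}\tag{$*$}
\text{$H^2(M;\R)$ is spanned by integral classes represented by bounded forms.}
\end{equation}

\emph{The subspace $H=q^*H^2(M;\R)$ is determined by the ring $H^*(E;\R)$.}
The bundle is classified by the boundary map $\partial\colon\pi_2(M)\to Z$. Splitting off a complement to the saturation of its image, we can write $E=E'\times T^a$, where $E'$ is a principal torus bundle over $M$ with finite fundamental group. Real classes of degree two on $E'$ are detected on $\pi_2(E')\subset\pi_2(M)$, so $H=H^2(E';\R)$. Hence $H^2(E;\R)=H\oplus\Lambda^2H^1(E;\R)$. Let $y\in H$, and let $j\ge1$ be minimal with $y^j=0$. For $0\ne\tau\in\Lambda^2H^1(E;\R)$ the class $(y+\tau)^j$ has the non-zero K\"unneth component $jy^{j-1}\tau$. Thus $y$ is the unique element of least nilpotency order in its coset modulo $\Lambda^2H^1(E;\R)$.

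\emph{There are uniformly Lipschitz homotopy equivalences $E_i\to E_1$.}
By [P] there is $\eta>0$, depending only on the dimension and the contractibility function, such that a continuous $\eta$-approximation between two of the $E_i$ is a homotopy equivalence. Take $\delta\ll\eta$, and assume that all $E_i$ are $\delta$-close to $E_1$. Choose a maximal $\delta$-separated set in $E_1$, and let $\mathcal N$ be the complex whose simplices are its subsets of diameter $\le20\delta$. The doubling constant bounds $\dim\mathcal N$. Extending over skeleta, we get a map $\mathcal N\to E_1$ which fixes the vertices and sends simplices to sets of diameter $\ll\eta$. We may take this one map to be Lipschitz. Transfer the net to $E_i$. Partitions of unity subordinate to the $5\delta$-balls give uniformly Lipschitz maps $E_i\to\mathcal N$. After smoothing, the composites are the required equivalences.

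These equivalences preserve $H$. Pulling back fixed forms from $E_1$, we find that $H$ is spanned by integral classes $y$ represented by bounded forms $\omega$. By averaging we make $\omega$ invariant under the torus.

\emph{These forms descend to $M$.}
Since $\omega$ differs from a basic form by the differential of an invariant form, there is a function $f\colon M\to V^*$ with $\omega(\xi,\cdot)=d\langle f,\xi\rangle$ for $\xi\in V$. Its differential is bounded. If we normalize $f$ to vanish at one point, $f$ is bounded as well. The form
\[
\omega+d\langle f,\theta\rangle=\omega+\langle df\wedge\theta\rangle+\langle f,\Omega\rangle
\]
is basic, closed and bounded. So it equals $q^*\omega'$ for a bounded closed form $\omega'$ on $M$.

The subgroup $\pi_2(E)=\ker\partial$ is a direct summand of $\pi_2(M)$. Hence $y|_{\pi_2(E)}$ extends to a class $x\in\Hom(\pi_2(M),\Z)=H^2(M;\Z)$. The difference $x-[\omega']$ vanishes on $\ker\partial$, so it has the form $\sum t_je_j$. Here $e_j=[\lambda_j(\Omega)]$ are the integral classes given by the linear forms $\lambda_j$ of (2). The integral class $x-\sum\lfloor t_j\rfloor e_j$ has a bounded representative and pulls back to $y$. The classes obtained in this way, together with the $e_j$, span $H^2(M;\R)$. This proves $(*)$.

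The product of three classes as in $(*)$ is an integer of size at most $\mathrm{const}\cdot\vol M$, so it is zero. Thus the cup form of $M$ vanishes, and by duality so do all products $H^2\times H^2\to H^4(M;\R)$.

Consider the real spectral sequence of $E'\to M$. We have $E_2^{1,*}=0$. We also have $E_3^{0,j}=0$ for $j>0$, because $d_2$ is injective on $E_2^{0,1}$. So only $d_2$ can hit $H^4(M;\R)$, and its image consists of sums of products. Therefore $q^*$ is injective on $H^4(M;\R)$. Since $q^*p_1(M)=p_1(E)$ and $E$ has a fixed diffeomorphism type, $p_1(M)$ is, modulo torsion, either zero or of bounded divisibility. Finally, $\chi(M)=0$ gives $b_3=2b_2+2$.

Up to isomorphism there are now finitely many possibilities for the system formed by $H_2(M;\Z)$, $b_3$, the cup form and $p_1$. By Zhubr's classification [Z], each such system belongs to finitely many diffeomorphism types. This is a contradiction. \qed

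\head{Proof of Theorem 3.}
Enumerate the diffeomorphism types of closed manifolds. If the theorem fails, choose $M_i\in\M$ which is not a free torus quotient of any of the first $i$ types. By the Proposition and Ferry's theorem, the manifolds $E_i\times T^5$ are all diffeomorphic along a subsequence. Since $M_i$ is a free torus quotient of $E_i\times T^5$, this is impossible. \qed

\head{Proof of Theorem 2.}
Write $M=E/T^l$ with $E$ from the finite list of Theorem 3. Then $\pi_j(M)\cong\pi_j(E)$ for $j\ge3$, and $\pi_2(M)\cong\pi_2(E)\oplus\Z^{l'}$ for some $l'\le l$. This gives the first assertion.

If $\pi_2(M)$ is finite, then $H^2(M;\Z)=0$ and $E=M\times T^l$. It remains to recall why $M\times T^l\cong M'\times T^l$ implies $M\cong M'$ for simply connected closed manifolds of dimension at least $5$. After composing with an automorphism of $T^l$, the diffeomorphism induces the identity on $\pi_1$. It then lifts to infinite cyclic covers and yields an $h$-cobordism between $M\times T^{l-1}$ and $M'\times T^{l-1}$. This is a product because $\mathrm{Wh}(\Z^{l-1})=0$. Now use induction on $l$. \qed

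\head{Proof of the Proposition.}
The proof has five steps.

\head{Step 1. Short paths.}
Suppose that a loop of length $<t$, based within distance $t$ of $x$, is null-homotopic in $B(x,\rho)$. It lifts to a loop in $B(\tilde x,2t)$, so it is already null-homotopic in $B(x,\varphi(2t))$. Thus triviality of a sufficiently short loop does not change if we move $x$ a little or replace $\rho$ by a smaller fixed radius. After rescaling and decreasing $\rho$ and $R$, we may assume that $\Ric\ge-(m-1)$ and $\rho=4$. Fix $r>0$ with $\varphi(10^4r)<1$.

An \emph{arrow} from $x$ is a point $a\in\tilde B_x$ of length $|a|:=d(\tilde x,a)<1000r$, regarded as a class of paths starting at $x$. By the observation just made, concatenation $ab$ and reversal $a^{-1}$ are well defined and obey the groupoid laws as long as the total length stays below $1000r$. This will always be the case. If $a$ goes from $x$ to $y$ and $|a|\le100r$, then $b\mapsto ab$ is an isometry from $B(\tilde y,100r)$ onto $B(a,100r)$. In particular, small balls about $a$ also contract according to $\varphi$. By Bishop--Gromov comparison, the balls $B(\tilde x,1)$ are uniformly doubling and have bounded volume.

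The group $\Gamma_x=\pi_1(B(x,4),x)$ acts freely on $\tilde B_x$ from the left. Put
\[
\|g\|=\sup\{d(gb,b): |b|\le r\}.
\]

\begin{lemma}
There is $\delta_0>0$, depending only on $m$, $r$ and $\varphi$, such that no non-trivial finite subgroup $G\subset\Gamma_x$ has an orbit $Gb$ of diameter $<\delta_0$ with $|b|\le r$.
\end{lemma}

\begin{proof}
We may assume that $G$ has prime order $n$. Put $t_0=\delta_0$, $t_{j+1}=\varphi(t_j+\delta_0)$ and $U_j=G\cdot B(b,t_j)$. If $\delta_0$ is small, the inclusions $U_j\subset U_{j+1}$ are null-homotopic for $j\le m$. By induction over skeleta, the $(m+1)$-skeleton of $EG$ maps equivariantly into $\tilde B_x$. So the inclusion $BG^{(m+1)}\to BG$ factors, up to homotopy, through the $m$-manifold $\tilde B_x/G$. But this inclusion is injective on $H^{m+1}(BG;\Z/n)\ne0$.
\end{proof}

Choose an $r/10$-dense set $P\subset M$ of fixed cardinality. For $p,p'\in P$ let $\A_{pp'}$ be the set of arrows from $p$ to $p'$ of length $<2r$. Put $Y_p=B(\tilde p,r)$ and $Y=\bigsqcup_{p\in P}Y_p$. The end point map $Y\to M$ is a surjective local isometry with finite fibres.

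If $b\in Y_p$ and $b'\in Y_{p'}$ have the same end point, then $bb'^{-1}\in\A_{pp'}$. This arrow is a locally constant function of $(b,b')\in Y\times_MY$, and every element of $\A_{pp'}$ arises in this way. As with an ordinary open cover, transition functions on $Y\times_MY$ which satisfy the cocycle identity define a bundle over $M$.

\head{Step 2. The lattice of short loops.}

\begin{lemma}
There are fixed $k\ge0$ and $\varepsilon>0$, lattices $N\subset\R^k$ which are $o(1)$-dense, and homomorphisms $\iota_p\colon N\to\Gamma_p$, $p\in P$, with the following properties.
\begin{enumerate}
\item[(i)] If $n\to0$, then $\|\iota_p(n)\|\to0$. If $g\in\Gamma_p$ and $\|g\|\to0$, then $g=\iota_p(n)$ with $n\to0$.
\item[(ii)] On the set $\{|n|<\varepsilon\}$ the map $\iota_p$ is injective, $\|\iota_p(n)\|<r$, and $\iota_p(n)\,a=a\,\iota_{p'}(n)$ for all $a\in\A_{pp'}$.
\end{enumerate}
\end{lemma}

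\begin{proof}
We use two facts from [PW, Sections 3 and 4]. They hold for the universal covers of the balls $B(p,4)$ in any sequence of closed $m$-manifolds with $\Ric\ge-(m-1)$.
\begin{itemize}
\item If the displacement of $g\in\Gamma_p$ tends to zero uniformly on some ball of fixed radius about $\tilde p$, then it does so on $B(\tilde p,1/10)$.
\item Along a subsequence, the sets $\{g\in\Gamma_p: d(g\tilde p,\tilde p)\le1/100\}$ converge equivariantly to a local group of isometries. Near the identity this local group is isomorphic to a Lie group.
\end{itemize}
Take exponential coordinates on the limit, scaled so that on the ball of radius $100$ multiplication is very $C^1$-close to addition. Composing with the approximations gives a map $u$ from a finite subset of $\Gamma_p$ onto an $o(1)$-dense subset of this ball. It satisfies $u(e)=0$ and respects products and inverses up to $o(1)$. Moreover, $\|g\|\to0$ if and only if $u(g)$ is defined and tends to $0$. Put $S(t)=S_p(t)=\{g:|u(g)|<t\}$. We may assume that $\|g\|<r$ on $S(100)$. For $f,g,h\in S(10)$ we have
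\begin{equation}\label{lip}
|u(g^{-1}h)|,\ |u(fg)-u(fh)|\ \le\ 2|u(g)-u(h)|+o(1).
\end{equation}

\emph{The groups $N_p$.}
For $t\le1$ let $N_p(t)$ be the group with generators $[g]$, $g\in S(t)$, and relations $[g][h]=[gh]$ whenever $g,h,gh\in S(t)$. We claim that for fixed $s<1$ the natural map $N_p(s)\to N_p:=N_p(1)$ is an isomorphism.

Consider the complex whose simplices are the subsets of $S(10)$ with $u$-image of diameter $<s/4$. Since $u(S(10))$ is $o(1)$-dense in a convex set, this complex is connected and simply connected. By \eqref{lip} we can label each oriented edge $(g,h)$ by $[g^{-1}h]\in N_p(s)$. The product of the labels around a triangle is trivial. Hence the product $\sigma(g)$ along an edge path from $e$ to $g$ is well defined.

Given $g,h\in S(1)$, join $e$ to $h$ inside $S(1)$ by steps of $u$-length $<s/10$. Left translation by $g$ gives an edge path from $g$ to $gh$ with the same labels. So $\sigma(gh)=\sigma(g)\sigma(h)$, and $\sigma$ defines a homomorphism $N_p\to N_p(s)$. For $t\in\{s,1\}$, each $g\in S(t)$ can be joined to $e$ inside $S(t)$, and the product of the labels then telescopes to $[g]$ in $N_p(t)$. Thus $\sigma$ is inverse to the natural map, which proves the claim.

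Let $\iota_p\colon N_p\to\Gamma_p$ be given by $[g]\mapsto g$. Its existence shows that $S(1)$ embeds in $N_p$.

\emph{The $N_p$ are one abelian group.}
By the first fact from [PW], $\|g\|\to0$ implies $\|a^{-1}ga\|\to0$ for any choice of $a\in\A_{pp'}$. Hence there are fixed $0<s'<s<1/10$ such that conjugation by any such $a$ maps $S_p(s)$ into $S_{p'}(1)$ and $S_p(s')$ into $S_{p'}(s)$. By the claim, it induces a homomorphism $\tau_a\colon N_p\to N_{p'}$. Checking on the generating set $S_p(s')$, we see that $\tau_e=\mathrm{id}$, and that $\tau_{a'}\tau_a=\tau_{aa'}$ whenever all three maps are defined.

The maps $\tau_{bb'^{-1}}$ therefore define a bundle of discrete groups over $M$. It is trivial because $M$ is simply connected. Since each $Y_p$ is connected, all the $N_p$ can be identified with one group $N$ so that every $\tau_a$ becomes the identity. For $a\in S_p(s')$ the map $\tau_a$ is conjugation by $[a]$. These elements generate $N$, so $N$ is abelian. We write it additively.

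\emph{Embedding $N$ in $\R^k$.}
Fix one point $p_0\in P$, let $k$ be the dimension of its limit group, and regard $S(1)=S_{p_0}(1)$ as a subset of $N$. The limit group is commutative near the identity. So if $g,h\in S(1)$ and $|u(g)\pm u(h)|<9/10$, then $g\pm h\in S(1)$ and $u(g\pm h)=u(g)\pm u(h)+o(1)$.

Now put $s=1/100$. Fix an $s/4$-dense cubical lattice $L\subset\R^k$, and choose elements of $S(s)$ whose $u$-images converge to its standard basis. They define a homomorphism $L\to N$, $\lambda\mapsto\hat\lambda$. For $|\lambda|\le1/2$ we have $\hat\lambda\in S(1)$ and $u(\hat\lambda)=\lambda+o(1)$.

For $g\in S(s)$ put $g_0=g$. Choose successively $\lambda_j(g)\in L$ within $s/4$ of $2u(g_j)$, and set $g_{j+1}=2g_j-\hat\lambda_j(g)\in S(s)$. Then
\[
\psi(g):=\sum_{j\ge0}2^{-j-1}\lambda_j(g)=u(g)+o(1).
\]
Suppose that $f=g+h$ with $f,g,h\in S(s)$. Define $\mu_j\in L$ by
\[
\mu_0=0,\qquad \mu_{j+1}=2\mu_j-\lambda_j(g)-\lambda_j(h)+\lambda_j(f),
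\]
so that $\hat\mu_j=g_j+h_j-f_j$. If $|\mu_j|\le4s$, then $|\mu_{j+1}|\le17s<1/2$. Hence $\mu_{j+1}=u(g_{j+1}+h_{j+1}-f_{j+1})+o(1)$, which gives $|\mu_{j+1}|\le4s$. So the $\mu_j$ stay bounded. Dividing by $2^j$ and letting $j\to\infty$ yields $\psi(f)=\psi(g)+\psi(h)$. Since $N=N_{p_0}(s)$, the map $\psi$ extends to a homomorphism $N\to\R^k$.

The set $S(s)+\hat L$ is closed under differences, so it is all of $N$. Also $\psi(\hat\lambda)=\lambda+o(1)|\lambda|$. Thus $\psi(N)$ contains the lattice $\psi(\hat L)$ with finite index and is itself a lattice. It is $o(1)$-dense because it contains $\psi(S(s))$.

Suppose that $\psi(n)\to0$, and write $n=g+\hat\lambda$ with $g\in S(s)$. Then $|\lambda|\le2s$, so $n\in S(1)$ and $u(n)=\psi(n)+o(1)\to0$. In particular, $\ker\psi$ embeds in $\Gamma_{p_0}$ as a finite subgroup whose elements have norm $o(1)$. It is trivial by Lemma 1, and we identify $N$ with $\psi(N)$.

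We have shown that $n\to0$ if and only if $n=[g]$ with $g\in S_{p_0}(1)$ and $\|g\|\to0$. The latter condition is preserved by each $\tau_a$, which replaces $g$ by $a^{-1}ga$. Any two points of $P$ are joined by a chain of at most $\#P$ arrows of length $<2r$. So the same equivalence holds at every $p\in P$, and this is (i). It also shows that no sequence $n\to0$ can violate (ii). Hence (ii) holds for some fixed $\varepsilon$.
\end{proof}

\head{Step 3. The bundle.}
The arrows $a\in\A_{pp'}$ act as isometric embeddings $B(\tilde p',10r)\to B(\tilde p,12r)$, and these balls are uniformly totally bounded. So for each $\eta>0$ the set $\A_{pp'}$ splits into boundedly many classes within which $\|aa'^{-1}\|<\eta$. By Lemma 2 we can therefore write
\[
a=\iota_p(c(a))\,f(a),\qquad c(a)\in N,\quad |c(a)|<\varepsilon/3,
\]
where $f(a)\in\A_{pp'}$ takes boundedly many values. For $a=\iota_p(n)$ with $|n|<\varepsilon/3$ we choose $c(a)=n$ and $f(a)=e$.

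For points $b_0,b_1,b_2$ in one fibre of $Y\to M$ put $a_{jj'}=b_jb_{j'}^{-1}$ and
\[
c(b_0,b_1)=c(a_{01}),\qquad \kappa(b_0,b_1,b_2)=c(a_{01})+c(a_{12})-c(a_{02}).
\]
If $b_0\in Y_p$, then $a_{01}a_{12}=a_{02}$ and Lemma 2(ii) give
\[
\iota_p(\kappa)=f(a_{02})f(a_{12})^{-1}f(a_{01})^{-1}.
\]
Since $|\kappa|<\varepsilon$, it follows that \emph{$\kappa$ takes boundedly many values}.

Let $\Sigma\subset N$ be a bounded set of bounded cardinality which contains $0$, the values of $\kappa$, a basis of $N$, and $k$ vectors converging to a basis of $\R^k$. Such a set exists because $N$ is $o(1)$-dense. Form the abelian group with generators $\tilde\sigma$, $\sigma\in\Sigma$, and relations $\tilde0=0$ and
\[
\tilde\sigma_1+\tilde\sigma_2=\tilde\sigma_3+\tilde\sigma_4
\quad\text{whenever}\quad\sigma_1+\sigma_2=\sigma_3+\sigma_4 .
\]
Let $A$ be its quotient by torsion. There are only finitely many such presentations. So we may assume that $A$ and its generators are independent of $i$. Fix a Euclidean structure on $W=A\otimes\R$.

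The surjection $A\to N$, $\tilde\sigma\mapsto\sigma$, extends to a linear map $\pi\colon W\to\R^k$. By the choice of $\Sigma$, we may assume that the maps $\pi$ converge to a surjection. Put $V=\ker\pi$ and $Z=V\cap A$. Since $N$ has rank $k$, the group $Z$ is a lattice in $V$. If $\Pi\colon W\to V$ is the orthogonal projection, then
\begin{equation}\label{split}
|w|\le\mathrm{const}\,(|\Pi w|+|\pi w|)\qquad\text{for all }w\in W .
\end{equation}

Next we need a smooth function $\beta\colon Y\to[0,1]$ with compact support such that, summing over any fibre,
\begin{equation}\label{part}
\sum\beta(b)=1,\qquad \sum|d\beta(b)|\le\mathrm{const}.
\end{equation}
Take a cut-off function with bounded gradient which equals $1$ on the balls $B(\tilde p,r/2)$, and divide it by its sum over the fibres. To check \eqref{part}, let $\nu(t)$ be the number of arrows from $x$ to $x$ of length $<t$. The fibre over $x$ has at most $\#P\cdot\nu(2r)$ points, and at least $\nu(r/4)$ of them have length $<r/2$. Covering $B(\tilde x,2r)$ by boundedly many balls of radius $r/8$ shows that $\nu(2r)\le\mathrm{const}\cdot\nu(r/4)$. This gives \eqref{part}.

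Let $\tilde\kappa\in A$ be the generator belonging to $\kappa\in\Sigma$, and define
\[
h(b_0,b_1)=\sum_b\beta(b)\,\tilde\kappa(b_0,b_1,b)\in W .
\]
Both $h$ and $dh$ are bounded on $Y\times_MY$. The identity
\[
\kappa(b_0,b_1,b)+\kappa(b_1,b_2,b)=\kappa(b_0,b_2,b)+\kappa(b_0,b_1,b_2)
\]
is one of the relations imposed on $A$. Therefore
\begin{equation}\label{cob}
h(b_0,b_1)+h(b_1,b_2)-h(b_0,b_2)=\tilde\kappa(b_0,b_1,b_2).
\end{equation}
Let $\bar c\in A$ be any preimage of $c\in N$, and put
\[
t(b_0,b_1)=\Pi\bigl(\bar c(b_0,b_1)-h(b_0,b_1)\bigr)\in V/Z .
\]
This does not depend on the preimage. The coboundary of $\bar c$ differs from $\tilde\kappa$ by an element of $Z$, so $t$ is a cocycle by \eqref{cob}. Its differential $dt=-\Pi\,dh$ is bounded. Let
\[
E=(Y\times V/Z)/\!\sim,\qquad (b_1,w)\sim(b_0,w+t(b_0,b_1)).
\]
The $V$-valued form $\alpha(b_0)=\sum_b\beta(b)\,dt(b,b_0)$ on $Y$ satisfies $\alpha(b_1)-\alpha(b_0)=dt(b_0,b_1)$. So $\theta=dw+\alpha$ is a connection form on $E$. By \eqref{part}, both $\alpha$ and $\Omega=\sum d\beta\wedge dt$ are bounded. Restricting a fixed basis of $\Hom(A,\Z)$ to $V$ completes the proof of assertion (2) of the Proposition.

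\head{Step 4. The total space does not collapse.}
The natural maps $F_p\colon Y_p\times V\to E$ are local diffeomorphisms. Since $\alpha$ is bounded, they pull the metric of $E$ back to metrics uniformly equivalent to the product metric.

\begin{lemma}
There is a fixed $\delta>0$ such that $F_p$ is injective on every $\delta$-ball with centre in $B(\tilde p,r/4)\times V$.
\end{lemma}

\begin{proof}
Otherwise there are distinct points $(y,w)$ and $(gy,w')$ with the same image, where $g\in\Gamma_p$, $|y|\le r/2$, and the distance between the two points tends to zero. Since $Z$ lies in the fixed lattice $A$, we have $g\ne e$. Moreover, $d(gy,y)\to0$, and $t(gy,y)\to0$ in $V/Z$.

The function $y'\mapsto t(gy',y')$ is uniformly Lipschitz near $y$. So for every fixed $j$ the cocycle identity gives $t(g^jy,y)\to0$. By total boundedness and the pigeonhole principle, for each $\eta>0$ there is a bounded $j\ge1$ with $\|g^j\|<\eta$. A diagonal choice gives exponents $j=j_i\ge1$ with
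\[
j\,d(gy,y)\to0,\qquad t(g^jy,y)\to0,\qquad\|g^j\|\to0 .
\]
By Lemma 2, $g^j=\iota_p(n)$ with $n\to0$.

Fix $J$, and put $y_s=\iota_p(sn)y$ for $s=0,\dots,J$. By our choice of $c$ we have $c(y_s,y_{s'})=(s-s')n$. So $\tilde\kappa$ vanishes on triples of these points. From \eqref{cob} and the bound on $dh$ we get
\[
h(y_J,y_0)=\sum_{s<J}h(y_{s+1},y_s)=J\,h(y_1,y_0)+o(1).
\]
As $h$ is bounded and $J$ is arbitrary, $h(y_1,y_0)\to0$. Since also $t(y_1,y_0)\to0$, the element $n$ has a preimage $\bar n\in A$ with $\Pi\bar n\to0$. Then $\bar n\to0$ by \eqref{split}, and so $\bar n=0$.

Thus $g^j=e$. The orbit of $y$ under the non-trivial finite group generated by $g$ has diameter at most $j\,d(gy,y)\to0$. This contradicts Lemma 1.
\end{proof}

Every point of $E$ has the form $F_p(b,w)$ with $|b|\le r/10$. By Lemma 3 and path lifting, $F_p$ is a uniformly bi-Lipschitz chart on a ball of fixed radius about $(b,w)$, and the image of this ball contains a ball of fixed radius in $E$. Hence the manifolds $E$ have a common contractibility function, and they are uniformly doubling below a fixed scale.

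To bound the diameter, it suffices to bound the distance in $E$ between $F_p(\tilde p,w)$ and $F_p(\tilde p,0)$ for all $w\in V$. Choose $z\in A$ at bounded distance from $w$. Then $\pi z=\pi(z-w)$ is a bounded element of $N$. As $N$ is $o(1)$-dense, we can write $\pi z=n_1+\dots+n_J$ with $J$ bounded, $n_j\in N$ and $|n_j|<\varepsilon/3$. Let $\bar n_j\in A$ be preimages of the $n_j$.

A shortest path in $Y_p$ from $\tilde p$ to $\iota_p(n_j)\tilde p$, taken with constant $V$-coordinate, has bounded length in $E$. It returns to the fibre over $p$ and changes the coordinate there by $-\Pi\bar n_j$, up to a bounded vector. Now $\sum\Pi\bar n_j\equiv\Pi z$ modulo $Z$, and $\Pi z$ is at bounded distance from $w$. So these $J$ paths, followed by a vertical segment of bounded length, join the two points.

Length spaces of bounded diameter which are uniformly doubling below a fixed scale are uniformly doubling at all scales. This proves assertion (1) of the Proposition.

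\head{Step 5. The alternative.}
If $k=0$, then $N=0$, $A=0$ and $E=M$. Lemma 3 then gives the first alternative of assertion (3).

Let $k\ge1$. By Lemma 2, the number $\nu$ of arrows of length $<r$ from $p\in P$ to itself tends to infinity. Since $\nu\cdot\vol B(p,r)\le\vol B(\tilde p,2r)$, we get $\vol M\to0$.

For the Euler characteristic we use a local form of an idea of Gottlieb [Go]. The arrows of length $<r$ form an oriented $2m$-manifold $\mathcal G$, and the map $\mathcal G\to M\times M$ given by the two end points is a local diffeomorphism. The trivial arrows form a copy of $M$ with normal bundle $TM$. Its self-intersection number is therefore $\chi(M)$.

Choose $0\ne n\in N$ with $n\to0$. For $b\in Y_p$ with end point $x$, put $\gamma(x)=b^{-1}\iota_p(n)b$. By Lemma 2 this is a well defined continuous section $\gamma\colon M\to\mathcal G$. It is nowhere trivial, and $\sup|\gamma|\to0$. Over a sufficiently small simplex containing $x$, sections of $\mathcal G$ can be regarded as maps into $\tilde B_x$. Using a fine triangulation of $M$ and the function $\varphi$, we can thus construct, skeleton by skeleton, a homotopy in $\mathcal G$ from the trivial section to $\gamma$. The two sections are disjoint, so $\chi(M)=0$. \qed

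\begin{thebibliography}{HKRX}

\bibitem[B]{B} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. 82 (1965).

\bibitem[BGT]{BGT} E. Breuillard, B. Green, T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya, M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem[FR]{FR} F. Fang, X. Rong, \emph{The second twisted Betti number and the convergence of collapsing Riemannian manifolds}, Invent. Math. 150 (2002).

\bibitem[Fe]{Fe} S. Ferry, \emph{Topological finiteness theorems for manifolds in Gromov--Hausdorff space}, Duke Math. J. 74 (1994).

\bibitem[Fr]{Fr} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[FY]{FY} K. Fukaya, T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

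\bibitem[GQT]{GQT} J. Ge, C. Qian, W. Tuschmann, \emph{Differentiable stability outside a set of codimension seven}, arXiv:2612.24806.

\bibitem[Go]{Go} D. Gottlieb, \emph{A certain subgroup of the fundamental group}, Amer. J. Math. 87 (1965).

\bibitem[G]{G} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem[GP]{GP} K. Grove, P. Petersen, \emph{Bounding homotopy types by geometry}, Ann. of Math. 128 (1988).

\bibitem[GPW]{GPW} K. Grove, P. Petersen, J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990); erratum 104 (1991).

\bibitem[GZ]{GZ} K. Grove, W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. 152 (2000).

\bibitem[HKRX]{HKRX} H. Huang, L. Kong, X. Rong, S. Xu, \emph{Collapsed manifolds with Ricci bounded covering geometry}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[KS]{KS} R. Kirby, L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Princeton, 1977.

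\bibitem[PW]{PW} J. Pan, J. Wang, \emph{Some topological results of Ricci limit spaces}, Trans. Amer. Math. Soc. 375 (2022); arXiv:2103.11344.

\bibitem[Pe]{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem[P]{P} P. Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).

\bibitem[PT]{PT} A. Petrunin, W. Tuschmann, \emph{Diffeomorphism finiteness, positive pinching, and second homotopy}, Geom. Funct. Anal. 9 (1999).

\bibitem[PrW]{PrW} C. Pro, F. Wilhelm, \emph{Stability, finiteness and dimension four}, preprint, 2020.

\bibitem[R]{R} X. Rong, \emph{Collapsed manifolds with local Ricci bounded covering geometry}, arXiv:2211.09998.

\bibitem[RY]{RY} X. Rong, X. Yao, \emph{A generalized $\pi_2$-diffeomorphism finiteness theorem}, arXiv:2002.12737.

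\bibitem[T]{T} W. Tuschmann, \emph{Geometric diffeomorphism finiteness in low dimensions and homotopy group finiteness}, Math. Ann. 322 (2002); arXiv:math/9908156.

\bibitem[W]{W} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

\bibitem[Z]{Z} A. V. Zhubr, \emph{Closed simply connected six-dimensional manifolds: proofs of classification theorems}, St. Petersburg Math. J. 12 (2001).

\end{thebibliography}

\end{document}
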